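\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathfrak M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sm}{\setminus}
\renewcommand{\emptyset}{\varnothing}

\title{Decidable Monadic Theories of Relational Structures:\\ Seese's Conjecture in All Arities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\C$ be a class of finite or countable structures with finitely many relations, of any arities. If the monadic second-order theory of $\C$ is decidable, then $\C$ is interpretable in a class of labelled trees. More precisely, every such class is either interpretable in trees or defines arbitrarily large grids. Neither a linear ordering nor a counting predicate is assumed.
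\end{abstract}

\section*{Introduction}

This paper is about the limits of decidability for monadic second-order (MSO) logic. Following a question of Elgot and Rabin \cite{ER}, B\`es and Rabinovich showed that a labelled linear ordering with a decidable MSO theory can be properly expanded without losing decidability, provided it has an interval of type $\omega$ or $-\omega$ \cite{BR11} or is countably infinite \cite{BR12}. They relate this to the search for ever larger classes of structures with a decidable MSO theory. Seese \cite{See} asked in 1991 where that search must end: is every class of countable structures with a decidable MSO theory interpretable in a class of trees? The affirmative statement is known as Seese's conjecture. The closest earlier results are these.
\begin{enumerate}[$\bullet$]
\item Seese \cite{See} proved it for planar graphs, and for graphs when quantification over edge sets is allowed. Courcelle \cite{Cou03,Cou06} treated uniformly sparse graphs and several other families.
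\item Courcelle and Oum \cite{CO} proved it for finite graphs under the stronger hypothesis that the theory stays decidable with a predicate for even cardinality. Hlin\v en\'y and Seese \cite{HS} treated matroids representable over a finite field.
\item Dawar and Sankaran \cite{DS} verified it for the known minimal hereditary graph classes of unbounded clique-width. For a recent discussion of the graph case see \cite[Section 10]{Sie}.
\end{enumerate}

We prove the conjecture for every finite relational signature (Theorem \ref{thm:main}). The argument of Courcelle and Oum rests on vertex-minors, which are specific to graphs, and we do not use their theorem.

The proof has three parts, all carried out in ultraproducts of finite structures which define no large grids. We first bound the width of a set with a definable linear ordering. We then show that such an ordering can be defined on any set which has no infinite indiscernible subset; this is the central step. Next we show that the members of an infinite indiscernible set lie in disjoint definable regions, each of which interacts with the rest of the structure in boundedly many ways. The main result follows by cutting off such regions, ordering what is left, and repeating inside each region.

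Several ideas come from earlier work. The study of indiscernibles in monadic theories goes back to Baldwin and Shelah \cite{BS}, and we rely on a theorem of Braunfeld and Laskowski \cite{BL}. Our notion of width is a variant of Blumensath's partition width \cite{Blu}. Definable orderings of graphs were studied by Blumensath and Courcelle \cite{BC}. The coding of tree nodes in Lemma \ref{lem:tree} is a version of a result of Campbell and K\"ohler \cite{CK}. The cells of Section \ref{sec:order} resemble the delayed decompositions of Bourneuf and Thomass\'e \cite{BT}, and their repeated use is modelled on levelling arguments for the chromatic number \cite{Sco}.

\section{Preliminaries}

\subsection{Width}

Fix a finite relational signature and a bound $r\ge2$ on its arities. A tuple is \emph{short} if its length is at most $r$. The \emph{rank} of a subset $X$ of a structure $M$ is the number of atomic types over $M\sm X$ realized by short tuples from $X$.

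A \emph{hierarchy} on a finite set is a binary tree of subsets whose root is the whole set and in which each inner node is partitioned by its two children. The \emph{width} of a finite structure is the least $c$ for which it has a hierarchy with singleton leaves and all nodes of rank at most $c$.

We say that $\psi$ defines the bijection $a_i\mapsto b_i$ if $\psi(a_i,b_j)$ holds exactly when $i=j$.

\begin{lem}\label{lem:rank}
\begin{enumerate}[(1)]
\item Rank does not increase on passing to a substructure. The ranks of $M\sm X$ and $X\cup X'$ are bounded in terms of those of $X$ and $X'$.
\item For every MSO formula $\psi(x,y,\bar Z)$ and every $p$ there is a bound on the size of the bijections which $\psi$ defines, with any parameters, from a subset of a set of rank at most $p$ to a subset of its complement.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The first assertion is clear. Fix a representative for each type realized in $X$. The type of an outside tuple over $X$ is determined by its type over the representatives. A tuple from $X\cup X'$ becomes one of boundedly many tuples if we replace first its part in $X$, and then the part of the result in $X'$, by representatives.

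(2) Expand $X$ and $M\sm X$ by predicates for their types. Then $M$ has a quantifier-free definition in their disjoint union. By the composition theorem for disjoint unions \cite{She}, the elements of $X$ realize boundedly many $\psi$-types over $M\sm X$.
\end{proof}

\subsection{Tame Classes}

An \emph{array} of size $n$ is a family of distinct elements $v_{ij}$, $1\le i,j\le n$, with the two equivalence relations ``same row'' and ``same column''. A class is \emph{tame} if no fixed pair of MSO formulas defines, with parameters, arbitrarily large arrays in its members. Equivalently, it does not define arbitrarily large grids. By relativization, the finite substructures of the members of a tame class form a tame class.

\begin{lem}\label{lem:undec}
A class with a decidable MSO theory is tame.
\end{lem}
\begin{proof}
A subset of an array represents a binary relation on its diagonal. So a class which is not tame has an interpretation with parameters whose outputs include all finite directed graphs. Deciding whether a first-order sentence holds in some output would separate the finitely satisfiable sentences from the unsatisfiable ones, contrary to Trakhtenbrot's theorem.
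\end{proof}

\subsection{Ultraproducts and Indiscernibles}

Until Section \ref{sec:main}, $\C$ is a tame class of finite structures closed under substructures. We view its members as first-order structures with a sort of elements and a sort of sets. Let $\M$ be any ultraproduct of a sequence of members of $\C$ by a nonprincipal ultrafilter on $\mathbb N$, and let $V$ be its sort of elements.

Apart from indiscernible families and the territories of Section \ref{sec:ind}, all subsets of $V$ that we consider are internal, so they can serve as parameters. Constructions on finite sets, such as building a tree by recursion, transfer to internal sets. The words \emph{finite} and \emph{bounded} have their standard meaning. \emph{Definable} means definable by an MSO formula with parameters.

The structure $\M$ is $\aleph_1$-saturated, and no pair of formulas defines arrays of all finite sizes in it. Our statements concern all such ultraproducts, so bounds obtained by compactness are uniform over $\C$.

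We may name finitely many parameters, called the \emph{base}. Unless called atomic, types refer to MSO formulas over the base, and so does indiscernibility. Indiscernible sequences are indexed by $\Q$. An \emph{indiscernible set} is a nonconstant sequence whose type is invariant under all permutations of the indices. An element or a collection of elements is \emph{attached} to an indiscernible sequence $I$ if $I$ is not indiscernible over it.

\begin{thm}\label{thm:BL}
Over any base, no formula in element variables has the independence property, and the following hold.
\begin{enumerate}
\item[\rm(D1)] If a collection of elements is attached to $I$, then so is one of its members.
\item[\rm(D2)] No element is attached to both of two mutually indiscernible sequences.
\end{enumerate}
\end{thm}
\begin{proof}
Equip $V$ with all relations defined over the base. By \cite[Theorem 1.1]{BL} and its corrigendum, a complete theory which does not admit coding on tuples is NIP, has endless indiscernible triviality, which is (D1), and is dp-minimal, which is (D2).

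Coding on tuples would give a formula $\varphi$, an infinite sequence $(\bar a_s)$ and elements $c_{s,t}$ such that, for increasing pairs, $\varphi(\bar a_{s'},\bar a_{t'},c_{s,t})$ holds exactly when $(s',t')=(s,t)$. By saturation, $\exists z\in P\,\varphi(\bar x,\bar y,z)$ would have the independence property for some set $P$. By \cite{Sim}, a theory with the independence property has it for a formula with parameters in two single variables. Such a formula defines all finite bipartite graphs, and hence arrays of all sizes.
\end{proof}

\begin{lem}\label{lem:triangle}
Let $(\bar t_{j,s})$, for $j<s$ in $\Q$, be a family of tuples such that the type of any finite list of them depends only on the order pattern of the indices. Suppose that a subtuple $\bar y_s$ of $\bar t_{j,s}$ does not depend on $j$. Call a coordinate \emph{bound} if its value in $\bar t_{j,s}$ is attached to $(\bar y_h)_{h>j}$. Write $\bar t=\bar u\bar v$, where $\bar u$ lists the bound coordinates. Then for $i<i'<j<s$ the tuples $\bar u_{j,s}\bar v_{j,s}$ and $\bar u_{j,s}\bar v_{i,i'}$ have the same type.
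\end{lem}
\begin{proof}
Observe that if $(\bar p_s\bar q_s)$ is indiscernible and $(\bar p_s)$ is indiscernible over all the $\bar q_s$, then the two sequences are mutually indiscernible. Indeed, finitely many $\bar p_s$ can be moved to the right of the $\bar q_s$ under consideration.

Fix $j$, let $s$ vary, and let $(v_s)$ be the values of an unbound coordinate. By (D1) and the observation, $(v_s)$ and $(\bar y_s)$ are mutually indiscernible. By (D2), no entry of any $\bar u_{j,s}$ is attached to $(v_s)$. By (D1) and the observation, $(\bar u_{j,s})_s$ is indiscernible over $(v_s)$, and then by (D1) over all the $\bar v_{j,s}$. So these two sequences are mutually indiscernible, and we may replace $\bar v_{j,s}$ by $\bar v_{j,j'}$, where $j<j'<s$.

Take $m$ with $j'<m<s$. Choose disjoint intervals $[h,h']$ below $m$, ordered like $\Q$ and including $[i,i']$ and $[j,j']$. The sequences $J=(\bar v_{h,h'})$ and $(\bar y_h)_{h>m}$ are mutually indiscernible, and every entry of $\bar u_{j,s}$ is attached to the second. By (D2) and (D1), $J$ is indiscernible over $\bar u_{j,s}$.
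\end{proof}

\subsection{Sparse Graphs}

\begin{lem}\label{lem:sparse}
\begin{enumerate}[(1)]
\item A definable family of graphs without a subgraph $K_{t,t}$ has bounded tree-width. One formula defines every subgraph of each member, using that member and subsets of its vertex set.
\item If $(\Gamma_{\bar c,e})$ is a definable family of graphs of bounded degree, where $e$ is a single element, then for some $t$ none of the graphs $\bigcup_e\Gamma_{\bar c,e}$ contains $K_{t,t}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A $K_{t,t}$-free graph of large enough average degree contains an induced subdivision of any prescribed graph \cite{KO}. Induced subdivisions of large grids define large arrays, so all subgraphs have bounded average degree. In such graphs, sets of edges can be coded in MSO by boundedly many sets of vertices \cite{Cou03}. This proves the second assertion. A graph of large tree-width has a large grid minor \cite{RS}. The rows and columns of this minor are the components of two subgraphs, and these define a large array.

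(2) Otherwise, compactness gives a value of $\bar c$ and nonconstant mutually indiscernible sequences $(a_i)$, $(b_j)$ over $\bar c$ such that $a_0b_0$ is an edge of some $\Gamma_{\bar c,e}$. Since degrees are bounded, $eb_0$ is attached to $(a_i)$. By (D1), so is $e$. Likewise $e$ is attached to $(b_j)$, contrary to (D2).
\end{proof}

\section{The Case of Ordered Sets}

In this section $D$ is a set with a definable linear ordering. Tuples and subsets of $D$ are ordered lexicographically, so choices among them can be made definably.

\begin{prop}\label{prop:ordered}
The set $D$, equipped with finitely many definable relations, has finite width.
\end{prop}

We shall find one graph of bounded degree which controls all the relations. An edge \emph{crosses} $X$ if exactly one of its ends is in $X$.

\begin{lem}\label{lem:control}
Let $(\Gamma_{\bar c})$ be a definable family of graphs of bounded degree on $D$, indexed by tuples of elements. There is a definable graph $\Gamma$ of bounded degree on $D$ such that, for every $X\subseteq D$, the number of edges of each $\Gamma_{\bar c}$ crossing $X$ is bounded in terms of the corresponding number for $\Gamma$.
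\end{lem}
\begin{proof}
We remove the indices one at a time. Write $\bar c=\bar c'e$. By Lemma \ref{lem:sparse}, $\bigcup_e\Gamma_{\bar c'e}$ is a union of boundedly many forests. After choosing roots, these are the graphs of partial functions defined by fixed formulas from $\bar c'$ and subsets of $D$. Taking the least subsets that work makes the functions definable from $\bar c'$.

For each such function $f$ and each value $z$, join consecutive elements of $f^{-1}(z)$, and join the least of them to $z$. This gives a definable family $(\Gamma'_{\bar c'})$ of bounded degree. If $n$ edges of $\Gamma'_{\bar c'}$ cross $X$, then at most $n$ values $z$ cover all the crossing edges of $\Gamma_{\bar c'e}$. As degrees are bounded, there are $O(n)$ such edges.
\end{proof}

Given a definable relation $\rho(\bar x,\bar y)$ and an interval of $D$ for each variable, we obtain a Boolean matrix with rows $\bar x$ and columns $\bar y$.

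\begin{lem}\label{lem:match}
There are finitely many partial injections, uniformly definable from the endpoints of the intervals, with the following properties. Each maps the interval of a variable in $\bar x$ into that of a variable in $\bar y$. The size of the largest tends to infinity with the number of distinct rows.
\end{lem}
\begin{proof}
Keep the least tuple for each of the $N$ distinct rows, and sort the rows lexicographically by their entries. Assign to each row the first column in which it differs from the next row. These columns distinguish all the rows, so there are at least $\log_2N$ of them. Keeping the least row for each gives a definable bijection between at least $\log_2N$ rows and columns.

Fix coordinates $x$ of $\bar x$ and $y$ of $\bar y$. Keep the least matched pair for each value of $x$, and then the least remaining pair for each value of $y$. This gives a partial injection. Among $L$ distinct $m$-tuples, some coordinate takes at least $L^{1/m}$ values. Applying this twice shows that one of the injections is large.
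\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ordered}]
Apply Lemmas \ref{lem:match} and \ref{lem:control} to every atomic formula and every division of its variables. Let $\Gamma$ be the union of the resulting graphs and the successor graph of $D$. It has bounded degree, and finite tree-width by Lemma \ref{lem:sparse}. So $D$ has a hierarchy with singleton leaves whose nodes are crossed by boundedly many edges of $\Gamma$.

A node $X$ and its complement are unions of boundedly many intervals. Take the intervals for $\bar x$ inside $X$ and those for $\bar y$ outside. The injections of Lemma \ref{lem:match} then cross $X$, so they have bounded size. Each of these boundedly many matrices therefore has boundedly many distinct rows, and $X$ has bounded rank.
\end{proof}

\section{The Case of Sets without Indiscernibles}\label{sec:order}

Fix a base. A set $S$ is \emph{orderable} if some linear ordering of $S$ is definable from the base and subsets of $S$. The restriction on parameters will let us order many disjoint sets simultaneously. The aim of this section is the following.

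\begin{prop}\label{prop:orderable}
A set which contains no infinite indiscernible set is orderable.
\end{prop}

\subsection{Orderable Sets and Trees}

\begin{lem}\label{lem:elements}
If a linear ordering of $S$ is definable from the base, subsets of $S$ and finitely many elements of $V$, then $S$ is orderable.
\end{lem}
\begin{proof}
Let one of the elements vary over the values for which the formula orders $S$, and take the union of the successor graphs. This union is defined without that element. By Lemma \ref{lem:sparse}, the original successor graph, and hence the ordering, is definable from the union and subsets of $S$. Repeat for the other elements.
\end{proof}

A \emph{tree on $S$} is a family of nonempty subsets, any two nested or disjoint, which contains $S$ and all its singletons. A \emph{transversal} is a subset of a node which meets each child of that node at most once.

\begin{lem}\label{lem:tree}
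Suppose that $S$ is not orderable. Every tree on $S$ definable from the base, subsets of $S$ and elements has a transversal which is not orderable.
\end{lem}
\begin{proof}
For $A\subseteq S$, call a leaf $\{x\}$ \emph{$A$-won} if $x\in A$, and an inner node $A$-won if some child is not. The other nodes are \emph{$A$-lost}. This is definable. Indeed, $v$ is $A$-won exactly when there is a nonempty $X\subseteq v$ such that, among the nodes contained in $v$ which meet $X$:
\begin{enumerate}[$\bullet$]
\item every inner node at odd distance from $v$ has all its children meeting $X$;
\item a leaf is in $A$ exactly when its distance from $v$ is even.
\end{enumerate}
The parity of a distance is expressed by guessing the union of every second difference of consecutive nodes on the path.

Prescribe the won nodes for two sets $A,A'$ from the root downwards. The root is won for both. A node won for a set gets exactly one lost child for that set, and a lost node gets none. If a node is won for both, we choose two different children. No node is then lost for both, and the labels of the leaves determine $A$ and $A'$. Each inner node now has a definable \emph{preferred} child: its $A$-lost child if it has one, and its $A'$-lost child otherwise.

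For an inner node $v$, let $T_v$ consist of the leaves reached from the other children of $v$ by following preferred children. The $T_v$ are disjoint transversals. Suppose that all transversals are orderable. By saturation, one formula orders every $T_v$ from subsets of $T_v$. Taking unions of these parameters orders all the $T_v$ at once. This orders the children of every node, with the preferred child first, and so orders $S$ lexicographically. By Lemma \ref{lem:elements}, $S$ is orderable, a contradiction.
\end{proof}

Call a set \emph{large} if it has a subset which is not orderable, and \emph{small} otherwise. Finite sets are small, and small sets are closed under subsets and finite unions. A set is \emph{homogeneous} for a relation if the relation is constant on its tuples of distinct elements.

\begin{prop}\label{prop:ramsey}
Let $\rho$ be a relation definable from the base and elements. Every large set has a large subset homogeneous for $\rho$.
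\end{prop}

This implies Proposition \ref{prop:orderable}. A set which is not orderable has infinite subsets homogeneous for any finitely many formulas, so by saturation it contains an infinite indiscernible set.

We prove Proposition \ref{prop:ramsey} by induction on the arity $d$ of $\rho$. The case $d=1$ is closure under unions. Let $d\ge2$. The \emph{value} of a $d$-tuple of distinct elements is the truth value, $0$ or $1$, of $\rho$ on it.

\subsection{Cells}

Suppose that $S$ is not orderable and has no large homogeneous subset. In this subsection, tuples are $d$-tuples of distinct elements of $S$. Say that $u$ \emph{distinguishes} $y,y'\in S\sm\{u\}$ if the transposition $(y\,y')$ changes the value of some tuple containing $u$. Not being distinguished by $u$ is an equivalence relation.

We build a tree on $S$ whose nodes are called \emph{cells}. Given a cell $A$ with at least two elements, identify the elements of $A$ which are distinguished by no element of $S\sm A$. If there are several classes, they are the children of $A$. Otherwise $A$ is \emph{stalled}, and its children are $\{a\}$ and $A\sm\{a\}$ for an arbitrary $a\in A$. In both cases:
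\begin{enumerate}
\item[(C)] no element outside a cell distinguishes two elements of a child of that cell.
\end{enumerate}
So permuting a child preserves the value of every tuple which has an entry outside the cell. In particular, for $u$ outside the cell and a given child of size at least $d$, the tuples with $u$ in position $i$ and all other entries in the child have a common value $e_i(u)$. We write $e(u)=(e_1(u),\dots,e_d(u))$.

The tree of cells need not be definable. The next proof approximates it by definable trees.

\begin{lem}\label{lem:cell}
Some cell has a large subset which meets every child of the cell in a small set.
\end{lem}
\begin{proof}
Suppose not, so that
\begin{enumerate}
\item[$(*)$] every large subset of a cell has a large subset in a child of the cell.
\end{enumerate}

\emph{Step 1: leaving a path.} Let $A_0\supset\dots\supset A_m$ be a path in the tree, of possibly nonstandard length, and let $T\subseteq A_0$ be large. We claim that $T$ has a large subset in a child of some $A_\ell$ which is not on the path.

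Call $A_m$ and the sets $A_\ell\sm A_{\ell+1}$ \emph{layers}. By $(*)$ it suffices to show that $T$ meets some layer in a large set. Suppose it does not. Let $m'$ be the last index with $|A_{m'}|\ge d$, and fix $d$ distinct elements $\bar x$ of $A_{m'}$. The set $T\cap A_{m'-1}$ is small, and we discard it. Shrinking $T$ further, we may assume that it is not orderable, that $e(u)$ has a constant value $e$ on it, and that the indices of the layers it meets have the same parity.

Suppose that all the $e_i$ equal $\varepsilon$. Consider the minimal nonempty sets $Z\subseteq T$ such that some tuple formed by all of $Z$ and entries of $\bar x$ has value $1-\varepsilon$. Each has at least two elements. Each lies in one layer, since by (C) the entries beyond its first layer can be replaced by entries of $\bar x$. The components of this hypergraph are thus small. By Lemma \ref{lem:tree}, some large set meets each component at most once. It is homogeneous, a contradiction.

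Otherwise we may assume $e_1\ne e_2$. Say that $u$ beats $v$ if $\rho(u,v,x_3,\dots,x_d)$ has value $e_1$ and $\rho(v,u,x_3,\dots,x_d)$ has value $e_2$. An element beats those in later layers. Put an arc from $u$ to $v$ unless $v$ beats $u$. The strong components of this digraph lie in layers, and the arcs order them linearly. So the components are small and every set meeting each at most once is orderable, contrary to Lemma \ref{lem:tree}.

\emph{Step 2: definable trees.} For $x\in S$, write $u\to v$ if $u$ distinguishes $v$ from $x$. Write $u\Rightarrow v$ if there is a path of one, two or three such arcs from $u$ to $v$. We use $B_x=S\sm\{x\}$. When $d=2$ we also use the two further choices
\[
B_x=\{v\in S\sm\{x\}:(\rho(v,x),\rho(x,v))=c\},\qquad c\in\{(0,1),(1,0)\}.
\]
For each choice, partially order $B_x$ by
\[
v'\prec v\quad\text{if}\quad\{u\in B_x:u\Rightarrow v'\}\subsetneq\{u\in B_x:u\Rightarrow v\}.
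\]
Put $U_1=B_x$. Let $M_j$ be the set of maximal elements of $U_j$, and let $U_{j+1}$ consist of the elements of $U_j$ below all of $M_j$. The nonempty $M_j$ form a sequence $\mu(x)$.

The unions $M_1\cup\dots\cup M_j$ are uniformly definable from $x$. To see this, let $Y^+$ be $Y$ together with the maximal elements among those below all of $Y$. Call $Y\subseteq X$ a cut of $X$ if every element of $X\sm Y$ is below every element of $Y$. Then $X\subseteq B_x$ is one of the unions exactly when $Y^+$ is a cut of $X$ for every cut $Y\ne X$.

Grouping the elements $x$ by the initial segments of $\mu(x)$ therefore gives a definable tree. Add $S$ to the base temporarily; it remains non-orderable. Apply Lemma \ref{lem:tree} once for each choice of $B_x$. We obtain a large $T\subseteq S$ such that, for each choice, any two distinct elements of $T$ have sequences with the same longest common initial segment $\sigma$. We shall find two elements whose sequences agree further.

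\emph{Step 3: a descent.} We construct a decreasing $\omega$-sequence of cells, each meeting $T$ in a large set. First, for each nonempty $\sigma$, choose an element of its last term. The cells containing it form a path, which we leave by Step 1. Thus the descent can start in a cell containing none of these elements.

Let $A$ be a cell which is not stalled, with parent $A^+$. Call a child $A'$ \emph{$\varepsilon$-pure} if every tuple from $A^+$ meeting both $A^+\sm A$ and $A'$ has value $\varepsilon$. There is at most one such child. Indeed, elements of two different children are distinguished on a tuple with an entry outside $A$. By (C) this tuple lies in $A^+$, so it and its transposed copy cannot both be covered by purity. For a stalled cell, declare $A\sm\{a\}$ pure for both values of $\varepsilon$.

Continue the descent by leaving the maximal $0$-pure path and the maximal $1$-pure path alternately. Consequently, for each $\varepsilon$, arbitrarily far along the descent there are three consecutive cells $A^+\supset A\supset A'$ of the tree and a tuple from $A^+$ of value $\varepsilon$ which meets $A^+\sm A$ and $A'$.

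Every element $w$ outside some cell of the descent has a vector $e(w)$, computed in later cells. We say that something occurs \emph{late} if it occurs for such elements $w$ inside every cell of the descent.

\emph{Step 4: backward arcs.} We claim that one choice of $B_x$ has the following property. For every cell $A$ of the descent there is a later cell $A'$ such that, for all $x\in A'$,
\begin{equation}\label{eq:back}
B_x\cap(A\sm A')\ne\emptyset,\quad\text{and}\quad u\Rightarrow v\ \text{ for all }u\in B_x\cap A',\ v\in B_x\sm A.
\end{equation}
Below, the auxiliary elements are chosen in the child of $A$ along the descent, and $A'$ is chosen well after they have left. The first half of \eqref{eq:back} will be clear.

(a) Suppose $d\ge3$ and both values occur late among the $e_j(w)$. Take $w,w'$ with $e_j(w)=0$ and $e_{j'}(w')=1$, and a position $i\ne j,j'$. By symmetry assume $e_i(v)=1$. Form a tuple with $v$ in position $i$, $w$ in position $j$, and the other entries in $A'\sm\{x\}$, including $u$. The transposition $(v\,x)$ changes its value from $1$ to $0$. So $u\to v$.

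(b) Suppose that only one value occurs late, say $0$. By Step 3 we can take a tuple of value $1$ with entries $w_0$ and $z$, where $e(w_0)$ is zero and $z$ lies in a cell $A''$ of the tree, along the descent, whose parent does not contain $w_0$. Replace the other entries one at a time by new elements of $A''$. The final value is $0$, so at some step replacing an entry $w$ changes the value from $1$ to $0$. By (C), $w\notin A''$, and we may permute $A''$ freely in the tuple just before this step.

With $u$ in place of $z$, that tuple shows $u\to w$. Now put $x$ in place of $z$. The transposition $(v\,x)$ changes the value from $1$ to some $e_i(v)$. So $w\to v$ if $e(v)$ is zero. If instead some $e_i(v)=1$, then $u\to v$ as in (a), using $w_0$ in another position.

(c) Suppose $d=2$ and both values occur late. If a nonconstant vector $c$ occurs late, use the corresponding $B_x$. Then $(\rho(u,v),\rho(v,u))$ is the reverse of $c$, so $u\to v$. Otherwise both constant vectors occur late, and we use $B_x=S\sm\{x\}$. Take a pair of elements with these two vectors, and a second such pair further along. There is an arc from $u$ to one element $w$ of the second pair. There is an arc from $w$ to the element $w'$ of the first pair with the opposite vector. Finally, one of $e(w),e(w')$ differs from $e(v)$, and that element has an arc to $v$.

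\emph{Step 5: agreement.} Pass to a subsequence $A_0\supset A_1\supset\cdots$ of the descent whose consecutive terms satisfy \eqref{eq:back} and are at least four steps apart in the tree. Let $x\in A_{12}$. By (C), an arc starting outside a cell cannot end in its child containing $x$. So, for $n\le11$, $u\notin A_n$ and $u\Rightarrow v$ imply $v\notin A_{n+1}$. Together with \eqref{eq:back} this gives, for $n\le9$,
\begin{equation}\label{eq:below}
v'\prec v\qquad\text{for all }v'\in B_x\cap A_{n+3},\ v\in B_x\sm A_n.
\end{equation}
If $U_j\not\subseteq A_0$, then $M_j$ avoids $A_3$. Hence $U_{j+1}\supseteq B_x\cap A_6$, and so $U_{j+1}\not\subseteq A_7$. Let $i$ be the length of $\sigma$, and suppose also that $x\in T$. If $i>0$, then $U_i\not\subseteq A_0$ by the start of Step 3. If $i=0$, then $U_1=B_x$. In both cases $U_{i+1}\not\subseteq A_7$.

By (C), for $u\notin A_{11}$, neither $u\in B_x$ nor $u\Rightarrow v$ depends on the choice of $x\in A_{12}$. By \eqref{eq:back}, every $u\in B_x\cap A_{11}$ satisfies $u\Rightarrow v$ for all $v\in B_x\sm A_{10}$. So the ordered set $B_x\sm A_{10}$ does not depend on $x$. For $j\le i+1$, the set $U_j$ has an element outside $A_7$. By \eqref{eq:below}, $M_j$ is therefore the set of maximal elements of $U_j\sm A_{10}$. By induction on $j$, the first $i+1$ terms of $\mu(x)$ exist and are the same for all $x\in T\cap A_{12}$. This contradicts the choice of $\sigma$.
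\end{proof}

\subsection{Proof of Proposition \ref{prop:ramsey}}

Suppose that $S_0$ is not orderable and has no large homogeneous subset. We construct non-orderable sets $S_0\supseteq S_1\supseteq\cdots$.

At stage $s\ge1$, apply Lemma \ref{lem:cell} to $S_{s-1}$. This gives a cell $A_s$ and a large $S'_s\subseteq A_s$ meeting each child in a small set. The cell $A_s$ is not stalled, so it has a parent $A_s^+$. Let $a_s$ be the element split off at the last stalled cell above $A_s$, and put $K_s=S_{s-1}\sm A_s^+$.

Choose $y_s,y'_s\in S'_s$ which lie in different children of $A_j$ for every $j\le s$. This is possible because finitely many small sets do not cover $S'_s$. For each $j\le s$ choose:
\begin{enumerate}[(i)]
\item a tuple from $S_{j-1}$ whose value is changed by $(y_s\,y'_s)$ and which has an entry $u_{j,s}\notin A_j$; by (C), $u_{j,s}\in A_j^+$;
\item if $A_j^+$ is not stalled, a tuple from $S_{j-1}$ whose value is changed by $(u_{j,s}\,y_s)$ and which has an entry $u'_{j,s}\notin A_j^+$.
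\end{enumerate}
Let $\bar t_{j,s}$ list $a_j,y_s,y'_s$ and these tuples. By the induction hypothesis, choose a non-orderable $S_s\subseteq S'_s$ which avoids all elements chosen so far and is homogeneous for every relation obtained by substituting at least one of them into $\rho$. This ensures:
\begin{enumerate}
\item[(P)] Let $i<i'<j<s$. In a tuple (i) or (ii), replace a nonempty set of entries, other than the transposed elements, by the corresponding entries of $\bar t_{i,i'}$. If the result has distinct entries, the transposition does not change its value.
\end{enumerate}

Stop after $k$ stages. Put $K=K_1\cup\dots\cup K_k$, and take $d$ distinct elements $\bar x$ of $S_k$. Define a digraph on $K$ with an arc from $u$ to $v\ne u$ when $(v\,x_1)$ changes the value of a tuple from $K\cup\bar x$ containing $u$. Its defining formula does not depend on $k$. We claim:
\begin{enumerate}
\item[(Q)] If $A_j^+$ is not stalled, then $u'_{j,s}$ is reachable from $a_j$, but not from $a_i$ for $i<j$.
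\end{enumerate}

Let $C_0\supset\dots\supset C_m=A_j^+$ be the path from the last stalled cell, so that $C_0\sm C_1=\{a_j\}$. For $0<h<m$, an element $v\in C_h\sm C_{h+1}$ is distinguished from $x_1$ by some $u\notin C_h$. By (C), $u\in C_{h-1}$, and the entries of the distinguishing tuple in $C_{h+1}$ can be moved into $\bar x$, keeping $x_1$ fixed. The other entries are in $K_j$. So all of $C_0\sm C_m$ is reachable from $a_j$, and this set contains $u'_{j,s}$ by (C).

Next, there is no arc from $K_i$ to $v\in K_j$ when $i<j$. Given a tuple meeting $K_i$, let $h\le i$ be least such that it meets $K_h$. The tuple lies in $S_{h-1}$, and $v,x_1\in A_h$. By (C), the transposition does not change its value. This proves (Q).

By Ramsey's theorem and compactness there are parameters $K,\bar x$ and, over them and the parameters of $\rho$, a family $(\bar t_{j,s})$ as in Lemma \ref{lem:triangle}, with $\bar y_s=y_sy'_s$. In this family the transpositions still change the values, and (P) and (Q) still hold.

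The coordinates $y_s,y'_s$ are bound, and $a_j$ is not. By Lemma \ref{lem:triangle} and (P), every entry of the tuple (i) is bound. If the cells $A_j^+$ used to form the family were stalled, we would have $u_{j,s}=a_j$, which is impossible. So the tuples (ii) are present. Since $u_{j,s}$ is bound, the same argument shows that $u'_{j,s}$ is bound. By Lemma \ref{lem:triangle}, $u'_{j,s}a_j$ and $u'_{j,s}a_i$ have the same type for $i<j$. This contradicts (Q). \qed

\section{The Case of Indiscernible Sets}\label{sec:ind}

We now analyse the only obstacle to ordering a set.

\begin{prop}\label{prop:petals}
There are numbers $p,k$, a formula defining a collection of $(k+1)$-tuples $(w,\bar c)$, and a formula assigning to each of them a set $P(w,\bar c)$, called a \emph{petal} with \emph{witnesses} $\bar c$, such that the following hold in every $\M$.
\begin{enumerate}[(1)]
\item If two petals meet, and neither contains a witness of the other, they are equal.
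\item Every set which is a union of petals with the same tuple of witnesses has rank at most $p$.
\item Let $I=(w_i)$ be an infinite indiscernible set over any base. Then $w_i$ and any $k$ other members define a petal $T_i$ which does not depend on those members. The $T_i$ are disjoint, and $w_i\in T_i$. Transposing $w_i$ and $w_j$ preserves the type of $I$ over any element outside $T_i\cup T_j$.
\end{enumerate}
\end{prop}

\subsection{Territories}

Let $I$ be an infinite indiscernible set of tuples, and let $v$ be an element. Call two indices equivalent if their transposition preserves the type of $I$ over $v$. Split $I$ into two infinite parts. By (D2) and (D1), one part is indiscernible over $v$ and the other part. It is then an indiscernible set over them: a formula ordering an infinite subset of $I$ would, by symmetry, define all orderings of it and have the independence property. So in every such splitting one part lies in a single class. It follows that all indices but at most one are equivalent.

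The \emph{territory} $T_i$ consists of the elements for which $i$ is the exceptional index. Territories are disjoint. By (D1), the members of $I$ whose territories avoid a given tuple form an indiscernible set over it.

For a finite set $\Delta$ of formulas, let $T_i^\Delta$ consist of the elements for which $\Delta$ witnesses that $i$ is exceptional. It is definable from the $i$th member and any sufficiently many others, by saying that exchanging the $i$th member with each of the others changes the $\Delta$-type. The territory $T_i$ is the directed union of the $T_i^\Delta$. We do not yet know that it is internal.

From now on $I=(w_i)$ consists of elements, and territories are taken over the empty base. An indiscernible sequence $(w_i,v_i)$ is \emph{$\psi$-linked} if, on every finite set of indices, $\psi$ defines the bijection $w_i\mapsto v_i$ with suitable parameters.

\begin{lem}\label{lem:terr}
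\begin{enumerate}[(1)]
\item No formula defines, with parameters, linear orderings of arbitrarily large finite subsets of $I$.
\item For every $\psi$ there is $\Delta$, independent of $I$, such that $v_i\in T_i^\Delta$ whenever $(w_i,v_i)$ is $\psi$-linked.
\item Every tuple $\bar u$ from $T_0$ occurs as $\bar u_0$ in an indiscernible sequence $(w_i\bar u_i)$ with $\bar u_i$ in $T_i$. Every such sequence is an indiscernible set with the same territories as $I$. The territories also stay the same over any base over which $I$ is indiscernible.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By symmetry the formula would define all orderings of these subsets. An ordering and a set define any partition into intervals, and two partitions define an array.

(2) If the $v_i$ are not attached to $I$, then $I$ is an indiscernible set over all of them. So $\psi$ defines all bijections between $n$ of the $w_i$ and the corresponding $v_i$. Two bijections define a cycle on the $w_i$, contrary to (1). Hence $v_i$ lies in a territory, which must be $T_i$ by indiscernibility. Compactness gives $\Delta$.

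(3) Existence follows from symmetry, Ramsey's theorem and saturation. On a finite set of indices, each coordinate of $\bar u_i$ is definable from $w_i$, using the set of values of that coordinate as a parameter. So if the sequence were not an indiscernible set, we could order large subsets of $I$, contrary to (1).

Consider the territories of the extended sequence, or those over a larger base. An element of the new territory of $0$ belongs in the same way to a sequence $(w_i,v_i)$, which is $\psi$-linked for some $\psi$. By (2) it lies in $T_0$. The converse inclusion is clear.
\end{proof}

We call the $\bar u_i$ \emph{conjugates} of $\bar u$. By (3),
\begin{equation}\label{eq:conj}
w_i\bar u_i\text{ and }w_j\bar u_j\text{ have the same type over every tuple avoiding }T_i\cup T_j.
\end{equation}
A \emph{far} conjugate is one whose territory avoids all other elements under consideration.

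\begin{lem}\label{lem:closed}
There are $\Delta_0$ and $p$, independent of $I$, such that $T_i=T_i^{\Delta_0}$ and every finite union of territories has rank at most $p$.
\end{lem}
\begin{proof}
For tuples from $\bigcup_iT_i$, write $\bar u\approx\bar u'$ if they have the same atomic type over the complement of finitely many territories. Then they have the same atomic type over every tuple which avoids the territories they meet. Indeed, by \eqref{eq:conj} we can move the parts of that tuple in other territories to far conjugates. Conjugates are equivalent. If $\bar u$ and $\bar v$ meet no common territory, their classes determine the class of $\bar u\bar v$, which we denote by $\bar u\otimes\bar v$. We extend this operation to arbitrary classes by taking conjugates.

\emph{Step 1: finitely many classes.} For each $\Delta$, the short tuples from $T_0^\Delta$ fall into finitely many classes. Otherwise, Ramsey's theorem and saturation give tuples $\bar u^n$ in $T_0^\Delta$ and tuples $\bar v^{n,n'}$ outside $T_0$, for $n<n'$ in $\Q$, such that $\bar v^{n,n'}$ separates the types of $\bar u^n$ and $\bar u^{n'}$, and the family is indiscernible over $I$. Let $J=(\bar v^{n,n'})$ run over disjoint intervals ordered like $\Q$. Then $\bar u^n\bar u^{n'}$ is attached to $J$.

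All terms of $J$ meet the same finitely many territories, which do not include $T_0$. Remove these indices from $I$. By (D1), the remainder and $J$ are mutually indiscernible, and some element of $T_0$ is attached to both. This contradicts (D2).

\emph{Step 2: separating a tuple.} A tuple in one territory is \emph{free} from $\bar v$ if it has the same atomic type over $\bar v$ as its far conjugates. By \eqref{eq:conj} and compactness, for each $\Delta_n$ there is $\Delta_{n+1}\supseteq\Delta_n$ such that short tuples from $T_i^{\Delta_n}$ are free from all tuples avoiding $T_i^{\Delta_{n+1}}$. Start from a set $\Delta_0$ specified below, and put $\Delta=\Delta_r$.

A short tuple $\bar t$ meeting $T_i^{\Delta_0}$ avoids $T_i^{\Delta_{n+1}}\sm T_i^{\Delta_n}$ for some $n<r$. We call its part in $T_i^{\Delta_n}$ its \emph{inner part}. Every subtuple of the inner part is free from the entries of $\bar t$ outside the inner part, together with any elements outside $T_i$.

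\emph{Step 3: a graph.} For sets $F,A$, say that a short tuple of distinct elements \emph{splits} if it can be divided into nonempty subtuples $\bar u,\bar v$ such that the atomic type of $\bar u$ over $\bar v\cup F$ is realized in $A$. Let $H$ be the graph joining elements which occur together in a tuple that does not split. Let $\psi(w,v;F,A,Z)$ say that $v$ has a neighbour in the component of $w$ in $H[Z]$. This formula depends only on the signature. Take for $\Delta_0$ the set given for $\psi$ by Lemma \ref{lem:terr}(2), together with equality.

By Step 1, the short tuples from $\bigcup_iT_i^\Delta$ form finitely many classes. Choose a finite $F$ over which these classes have distinct atomic types, for tuples whose territories avoid $F$. Choose $r$ territories avoiding $F$. Let $A$ be a finite subset of $\bigcup_iT_i^\Delta$ lying in these territories and containing, in each of them, a representative of every class of short tuples from $T_0^\Delta$. For now, ignore the indices whose territories meet $F\cup A$. We have two facts.
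\begin{enumerate}[(a)]
\item Every neighbour of $T_i^{\Delta_0}$ in $H$ lies in $T_i$. For suppose that a short tuple meets $T_i^{\Delta_0}$ and leaves $T_i$. One of the $r$ chosen territories avoids it, and the representative of its inner part in that territory shows that it splits.
\item If a tuple from $T_i^\Delta$ splits as $\bar u\bar v$, then its class is $\bar u\otimes\bar v$. Indeed, for the realization $\bar u'$ in $A$, the choice of $F$ gives $\bar u'\approx\bar u$ and $\bar u'\bar v\approx\bar u\bar v$.
\end{enumerate}

Let $X_i$ be the component of $w_i$ in $H[T_i^{\Delta_0}]$. If $v$ has a neighbour in $X_i$, then $v\in T_i$ by (a). By \eqref{eq:conj} and (a), its conjugate $v_j$ has a neighbour in $X_j$ and in no other $X_h$. Taking for $Z$ a finite union of the $X_j$ shows that $(w_j,v_j)$ is $\psi$-linked. So $v\in T_i^{\Delta_0}$, and hence $v\in X_i$. Thus $X_i$ is a component of $H$.

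\emph{Step 4: rank.} Let $\bar u\bar v$ be a short tuple of distinct elements, with $\bar u$ nonempty and in $X_i$, and $\bar v$ outside $X_i$. Write $\bar v=\bar v_1\bar v_2$, where $\bar u\bar v_1$ is the inner part. Split the inner part repeatedly until no piece splits. Each piece is inside $X_i$ or disjoint from it. By (b), $\bar u\bar v_1\approx\bar u'\bar v'_1$ for far conjugates $\bar u',\bar v'_1$ in different territories. By Step 2, the tuples
\[
\bar u\bar v_1\bar v_2,\qquad\bar u'\bar v'_1\bar v_2,\qquad\bar u'\bar v_1\bar v_2
\]
have the same atomic type. So tuples from $X_i$ are free from everything outside $X_i$.

Given a short tuple from a finite union of the $X_i$, we can therefore replace its parts by far conjugates one at a time. This shows that its class determines its atomic type over the complement of the union. By Step 1, these unions have bounded rank. An element of $T_i\sm X_i$ would give a linked sequence of conjugates crossing these unions, contrary to Lemma \ref{lem:rank}(2). So $T_i=X_i=T_i^{\Delta_0}$. By symmetry the conclusions hold for the ignored indices too.

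Finally, the rank of $T_0^{\Delta_0}$ is finite for every $I$, so it is uniformly bounded by compactness. This bounds the number of classes and gives $p$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:petals}}

Let $P(w,\bar c)$ be given by the formula defining $T_0^{\Delta_0}$ from $w=w_0$ and a fixed number of other members, taken from the beginning of $\bar c$. We admit the $(k+1)$-tuples of distinct elements which are homogeneous for a finite set $\Sigma$ of formulas. Property (3) holds by Lemmas \ref{lem:terr} and \ref{lem:closed}.

A failure of (2) is witnessed by at most $r(p+1)$ petals. By compactness, (1) and (2) will hold for large enough $k$ and $\Sigma$ if they hold when $(w,\bar c)$ is an infinite indiscernible set. We check this case.

For (1), consider $(w_j)$ and $(w'_j)$, with territories $T_j$ and $T'_j$, such that $w_j\notin T'_0$ and $w'_j\notin T_0$ for $j\ne0$. Suppose that $a\in T_0\cap T'_0$ and $b\in T'_0\sm T_0$. Let $b_j\in T'_j$ be conjugates of $b$. They are linked to the $w'_j$, so by Lemma \ref{lem:rank}(2) only finitely many lie in $T_0$. By Lemma \ref{lem:terr}, $(b_j)$ has the same territories as $(w'_j)$. Hence $T'_0$ is definable from elements outside $T_0$. By \eqref{eq:conj}, almost all conjugates $a_j\in T_j$ of $a$ lie in $T'_0$. They are linked to the $w_j\notin T'_0$, contrary to Lemma \ref{lem:rank}(2). So $T'_0\subseteq T_0$, and equality follows by symmetry.

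For (2), consider finitely many distinct petals $P(w^h,\bar c)$. They are disjoint by (1). We can add the $w^h$ to $\bar c$ one at a time and keep an indiscernible set. Indeed, each lies in no territory of the set built so far, and has the right type over $\bar c$. So the petals are territories of one indiscernible set, and Lemma \ref{lem:closed} applies. \qed

\section{Main Result}\label{sec:main}

\begin{thm}\label{thm:main}
For a class $\mathcal K$ of finite or countable structures over a finite relational signature, the following are equivalent.
\begin{enumerate}[(1)]
\item $\mathcal K$ is contained in a class with a decidable MSO theory.
\item $\mathcal K$ is tame.
\item The finite substructures of the members of $\mathcal K$ have bounded width.
\item One MSO interpretation produces every member of $\mathcal K$ from a rooted tree of bounded degree and height at most $\omega$, labelled over a fixed finite alphabet.
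\end{enumerate}
\end{thm}

The implication from (1) to (4) is Seese's conjecture. The next lemma combines the three preceding sections. Here $\C$ is again a tame class of finite structures closed under substructures. We take $p$ from Proposition \ref{prop:petals}, increased so that singletons and whole structures have rank at most $p$.

\begin{lem}\label{lem:split}
For every $n$ there is $c$ with the following property. If $M\in\C$ and $Y\subseteq M$ has at most $n$ elements, then $M$ has a hierarchy with all nodes of rank at most $c$, in which every leaf is a singleton or a set of rank at most $p$ disjoint from $Y$.
\end{lem}
\begin{proof}
By compactness it suffices to find such a hierarchy, with some finite $c$, in every $\M$ and for every finite $Y$.

For $R\subseteq V$, an \emph{$R$-petal} is a petal which avoids $R$ and has its witnesses in $R$. By Proposition \ref{prop:petals}(1), distinct $R$-petals are disjoint. Choose a minimal set $R\supseteq Y$ such that the $R$-petals cover $V\sm R$. One exists, since $V$ qualifies. Add $R$ and the elements of $Y$ to the base.

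Suppose that $R$ contains an infinite indiscernible set $(w_i)$, and put $R'=R\sm T_0$. By indiscernibility and disjointness, $T_0$ avoids $Y$. It is an $R'$-petal. An element $v\notin R\cup T_0$ lies in an $R$-petal whose witnesses avoid $T_j$, for some $j$ with $v\notin T_j$. By Proposition \ref{prop:petals}(3), $v$ also lies in an $R$-petal whose witnesses avoid $T_0$. That is an $R'$-petal. So $R'$ contradicts the minimality of $R$.

By Proposition \ref{prop:orderable}, $R$ is orderable. Group the $R$-petals according to their least tuple of witnesses. The unions of the groups and the singletons of $R$ form a definable partition of $V$, with a definable linear ordering of its parts. Each part has rank at most $p$.

Choose in each part boundedly many elements whose tuples realize all its atomic types of short tuples. Let $D$ contain one element from each part. The chosen elements are the values of finitely many definable functions $f_1,\dots,f_q$ on $D$. Equip $D$ with all relations $\alpha(f_{i_1}(x_1),\dots,f_{i_m}(x_m))$, where $\alpha$ is atomic. By Proposition \ref{prop:ordered} it has a hierarchy of bounded rank with singleton leaves.

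Replace each element of $D$ by its part. Ranks remain bounded, since in an atomic formula we can replace the arguments in each part by chosen ones, one part at a time. Finally, divide each group into its petals by any hierarchy. The new nodes have rank at most $p$ by Proposition \ref{prop:petals}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:undec} gives (1)$\Rightarrow$(2). For (4)$\Rightarrow$(1), the class of all outputs of the interpretation has a decidable theory by Rabin's theorem \cite{Rab}.

For (2)$\Rightarrow$(3), let $\C$ be the class of finite substructures. Let $M\in\C$, and let $X\subseteq M$ have rank at most $p$ and at least two elements. Choose $Y_0\subseteq M\sm X$, of size bounded in terms of $p$, whose tuples realize all atomic types over $X$ of short tuples from $M\sm X$. Subsets of $X$ have the same rank in $M$ as in the substructure $X\cup Y_0$.

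Apply Lemma \ref{lem:split} to this substructure, with $Y=Y_0\cup\{x\}$ for some $x\in X$. Delete $Y_0$ from the hierarchy. By Lemma \ref{lem:rank} we obtain a hierarchy on $X$ whose ranks are bounded independently of $M$ and $X$. Its leaves are proper subsets of $X$ of rank at most $p$. Starting with $X=M$ and repeating at the leaves bounds the width of $M$.

For (3)$\Rightarrow$(4), enumerate $M\in\mathcal K$ and embed it in an ultraproduct of its finite substructures. The ultraproduct has an internal hierarchy of bounded rank with singleton leaves. A \emph{region} is a difference $X\sm Y$, where $X$ is a node and $Y$ is empty or a smaller node. The traces of regions on $M$ have bounded rank by Lemma \ref{lem:rank}.

Suppose that the region $X\sm Y$ contains at least two elements of $M$, and let $a$ be the first. If $Y$ is empty, divide the region into $\{a\}$ and $X\sm\{a\}$. Otherwise let $Z$ be the least node containing $a$ and $Y$, with children $Z_a\ni a$ and $Z_Y\supseteq Y$. Divide the region into
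\[
X\sm Z,\qquad\{a\},\qquad Z_a\sm\{a\},\qquad Z_Y\sm Y.
\]
Repeat this, keeping the nonempty traces. We obtain a tree in which every node has at most four children and every element of $M$ is a leaf at finite depth.

Number the children of each node, and number the atomic types of its short tuples over its complement. The type of a tuple at a node is determined by the types of its parts at the children. Label each node with this finite table and its number among its siblings. Label each leaf with the types of its constant tuples, and the root with the atomic facts belonging to each type. Boundedly many labels suffice. An MSO formula decides whether a tuple of leaves satisfies a relation by guessing the types along the finite paths to the root and checking the tables.
\end{proof}

\section{Further Results and Open Questions}

The proof of (3) from (1) does not use countability. Thus the finite substructures of any structure over a finite relational signature with a decidable MSO theory have bounded width. If (3) fails, the arrays are defined inside finite substructures, so the weak MSO theory is undecidable as well. Hence Seese's conjecture also holds for weak MSO logic.

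Our bounds come from compactness. It would be useful to have an explicit bound on the width in terms of the size of definable arrays.

The theorem produces labelled trees, but says nothing about their theories. One can ask whether a countable structure with a decidable MSO theory is always interpretable in a labelled tree whose own theory is decidable.

Finally, we do not settle whether the non-maximality results of \cite{BR11,BR12} extend to all countably infinite structures. For finite relational signatures, Theorem \ref{thm:main} confines this monadic form of the Elgot--Rabin question to structures interpretable in labelled trees.

\begin{thebibliography}{99}\small
\bibitem{BS} J.~T. Baldwin and S.~Shelah. Second-order quantifiers and the complexity of theories. \emph{Notre Dame J. Formal Logic} 26 (1985), 229--303.
\bibitem{BR11} A.~B\`es and A.~Rabinovich. Decidable expansions of labelled linear orderings. \emph{Log. Methods Comput. Sci.} 7(2:5) (2011).
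\bibitem{BR12} A.~B\`es and A.~Rabinovich. On countable chains having decidable monadic theory. \emph{J. Symbolic Logic} 77 (2012), 593--608.
\bibitem{Blu} A.~Blumensath. A model-theoretic characterisation of clique width. \emph{Ann. Pure Appl. Logic} 142 (2006), 321--350.
\bibitem{BC} A.~Blumensath and B.~Courcelle. Monadic second-order definable graph orderings. \emph{Log. Methods Comput. Sci.} 10(1) (2014).
\bibitem{BT} R.~Bourneuf and S.~Thomass\'e. Bounded twin-width graphs are polynomially $\chi$-bounded. arXiv:2303.11231.
\bibitem{BL} S.~Braunfeld and M.~C. Laskowski. Characterizations of monadic NIP. \emph{Trans. Amer. Math. Soc. Ser. B} 8 (2021), 948--970. Corrigendum, ibid.\ 11 (2024).
\bibitem{CK} R.~Campbell and N.~K\"ohler. The role of counting quantifiers in laminar set systems. arXiv:2512.02617.
\bibitem{Cou03} B.~Courcelle. The monadic second-order logic of graphs XIV: uniformly sparse graphs and edge set quantifications. \emph{Theoret. Comput. Sci.} 299 (2003), 1--36.
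\bibitem{Cou06} B.~Courcelle. The monadic second-order logic of graphs XV: on a conjecture by D.~Seese. \emph{J. Appl. Log.} 4 (2006), 79--114.
\bibitem{CO} B.~Courcelle and S.~Oum. Vertex-minors, monadic second-order logic, and a conjecture by Seese. \emph{J. Combin. Theory Ser. B} 97 (2007), 91--126.
\bibitem{DS} A.~Dawar and A.~Sankaran. MSO undecidability for hereditary classes of unbounded clique-width. \emph{CSL 2022}. arXiv:2011.02894.
\bibitem{ER} C.~C. Elgot and M.~O. Rabin. Decidability and undecidability of extensions of second (first) order theory of (generalized) successor. \emph{J. Symbolic Logic} 31 (1966), 169--181.
\bibitem{HS} P.~Hlin\v en\'y and D.~Seese. Trees, grids, and MSO decidability: from graphs to matroids. \emph{Theoret. Comput. Sci.} 351 (2006), 372--393.
\bibitem{KO} D.~K\"uhn and D.~Osthus. Induced subdivisions in $K_{s,s}$-free graphs of large average degree. \emph{Combinatorica} 24 (2004), 287--304.
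\bibitem{Rab} M.~O. Rabin. Decidability of second-order theories and automata on infinite trees. \emph{Trans. Amer. Math. Soc.} 141 (1969), 1--35.
\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors V: excluding a planar graph. \emph{J. Combin. Theory Ser. B} 41 (1986), 92--114.
\bibitem{Sco} A.~D. Scott. Induced trees in graphs of large chromatic number. \emph{J. Graph Theory} 24 (1997), 297--311.
\bibitem{See} D.~Seese. The structure of the models of decidable monadic theories of graphs. \emph{Ann. Pure Appl. Logic} 53 (1991), 169--195.
\bibitem{She} S.~Shelah. The monadic theory of order. \emph{Ann. of Math.} 102 (1975), 379--419.
\bibitem{Sie} S.~Siebertz. Definable decompositions for graphs of bounded cliquewidth. arXiv:2611.36387.
\bibitem{Sim} P.~Simon. A note on stability and NIP in one variable. arXiv:2103.15799.
\end{thebibliography}

\end{document}
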